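\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Nm}{\mathrm{N}}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
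\numberwithin{equation}{section}

\begin{document}

\title{Unit equations with exponentially many solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct sets of places $S$ for which the $S$-unit equation $x+y=1$ has many solutions, with an estimate that is uniform in the global field. In every characteristic $p>0$ this produces $e^{c_p|S|}$ solutions that are not $p$-th powers, so the exponential upper bound of Koymans--Pagano has the correct order of growth. In characteristic zero we obtain exponential growth in the rank for $x_1+\dots+x_m=1$ whenever $m\geq 4$, matching the upper bound of Evertse--Schlickewei--Schmidt. The proofs combine a pigeonhole argument of Konyagin--Soundararajan with towers of global fields having many primes of small norm.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we study the question of whether the number of solutions of a unit equation can grow exponentially with the rank of the group of units, as the known upper bounds allow. We show that it can for the equation $x+y=1$ in every positive characteristic. In characteristic zero we show the same for equations in four or more variables; there, the cases of two and three variables are left open.

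\subsection{Setting}

Let $K$ be a field and let $\Gamma\subset K^\times$ be a finitely generated subgroup of rank $r\geq1$. A solution of
\begin{equation}\label{eq:unit}
x_1+\dots+x_m=1,\qquad x_1,\dots,x_m\in\Gamma,
\end{equation}
is \emph{non-degenerate} if no nonempty subsum of the left-hand side vanishes.

In characteristic zero there are at most $\exp(O_m(r))$ non-degenerate solutions. For $m=2$ this is due to Beukers--Schlickewei \cite{BS}, following Evertse's bound for $S$-units \cite{Ev}, and for general $m$ it is due to Evertse--Schlickewei--Schmidt \cite{ESS}.

In characteristic $p$ the Frobenius map produces new solutions from old ones, and one has to discard these. Let $\cN_p(s)$ be the maximum, over all global function fields $K$ of characteristic $p$ and all sets $S$ of $s$ places of $K$, of the number of solutions of
\[
x+y=1\qquad\text{in $S$-units $x,y$ with $x\notin K^p$.}
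\]
Koymans--Pagano \cite{KP}, settling a conjecture of Voloch \cite{Vol}, proved an analogue of the Beukers--Schlickewei theorem which gives $\cN_p(s)\leq\exp(O(s))$.

The classical lower bounds are much smaller. Over $\Q$, Erd\H{o}s--Stewart--Tijdeman \cite{EST} found sets of $s$ primes for which $x+y=1$ has at least $\exp(s^{1/2-\epsilon})$ solutions, and conjectured that the maximum is $\exp(s^{2/3+o(1)})$. Konyagin--Soundararajan \cite{KS} raised the exponent $1/2$ to $2-\sqrt2=0.585\ldots$

\subsection{The construction}

Our main tool is a version of the theorem of \cite{KS} in which the field is allowed to vary. Let $K$ be a number field of degree $n$ and discriminant $\Delta$, or the function field of a curve of genus $g$ over $\F_q$ with a chosen rational point $\infty$. Accordingly, let $\cO$ be the ring of integers of $K$ or the ring of functions regular away from $\infty$, and put
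\[
D=2^n|\Delta|\qquad\text{or}\qquad D=q^{g+1}.
\]
For a finite set $T$ of primes of $\cO$, write $U_T$ for the group of elements of $K^\times$ having valuation zero at all primes of $\cO$ outside $T$.

\begin{thmintro}[Theorem~\ref{thm:two}]\label{thmA}
Let $\sqrt2-1<\alpha<1$. There are constants $c,C>0$, depending only on $\alpha$, with the following property. Let $Y\geq2$, let $T$ be a set of primes of $\cO$ of norm at most $Y$, and suppose that
\begin{equation}\label{eq:H}\tag{H}
E:=|T|\,Y^{-\alpha}\log Y\;\geq\; C\log(DY).
\end{equation}
Then there is a nonzero ideal $\fd\subset\cO$ of norm at most $e^{E}$ such that $x+y=1$ has at least $e^{cE}$ solutions in $U_{T\cup\{\fp\,\mid\,\fd\}}$. For each of these solutions, $x/y$ has valuation $\pm1$ at some prime of $T$.
\end{thmintro}

Taking $K=\Q$ and all primes up to $Y$ gives back the exponent $2-\sqrt2$. We use the theorem in the opposite regime, where $Y$ is fixed and the field grows. In that regime $E$ is proportional to $|T|$.

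\subsection{Applications}

When $q$ is a square, there are curves over $\F_q$ of arbitrarily large genus $g$ with about $q^{1/2}g$ rational points. Since $\sqrt2-1<1/2$, these curves satisfy \eqref{eq:H} for suitable $\alpha$ once $q$ is large. This determines the order of growth of $\log\cN_p(s)$.

\begin{thmintro}[Theorem~\ref{thm:charp}]\label{thmB}
There is an absolute constant $c>0$ such that, for every prime $p$ and every $s$ sufficiently large in terms of $p$,
\[
\cN_p(s)\geq\exp\bigl(c\,p^{-5/6}s\bigr).
\]
In particular, $\log\cN_p(s)\asymp_p s$.
\end{thmintro}

Thus no bound of the shape conjectured in \cite{EST} holds uniformly over global fields. Theorem~\ref{thmB} also yields exponentially many elliptic curves with good reduction outside $S$, even after discounting twists and Frobenius (Corollary~\ref{cor:ell}).

The towers of number fields at our disposal satisfy \eqref{eq:H} only for $\alpha<1/4$. For four variables, however, the threshold $\sqrt2-1$ drops to $\sqrt{3/2}-1=0.224\ldots$ (Theorem~\ref{thm:four}), and we obtain the following.

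\begin{thmintro}[Theorem~\ref{thm:char0}]\label{thmC}
There is an absolute constant $c>0$ such that, for every $m\geq4$ and every $r$ sufficiently large in terms of $m$, there is a finitely generated group $\Gamma\subset\R^\times$ of rank $r$, consisting of totally real algebraic numbers, for which \eqref{eq:unit} has at least $e^{cr}$ non-degenerate solutions.
\end{thmintro}

Hence, for each $m\geq4$, the exponential dependence on the rank in \cite{ESS} cannot be improved.

\subsection{Further directions}

We do not know whether Theorem~\ref{thmC} holds for $m=2$ or $m=3$. By Theorem~\ref{thmA}, exponential growth for $m=2$ along a sequence of ranks would follow from the existence of number fields of unbounded degree satisfying \eqref{eq:H} for some fixed $Y$ and some $\alpha>\sqrt2-1$. It would also be interesting to know whether the factor $p^{-5/6}$ in Theorem~\ref{thmB} can be removed.

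\subsection{Related works}

The idea of selecting a popular difference of smooth numbers and adjoining its prime factors to $S$ comes from \cite{EST}. The refinement in which the difference is first made divisible by a smooth modulus is due to Konyagin--Soundararajan \cite{KS}, and the proof of Theorem~\ref{thmA} follows their argument. The refinement is essential here: without it the threshold would be $\alpha=1/2$, which the curves used for Theorem~\ref{thmB} do not exceed. For $m$ variables over $\Q$, Evertse--Moree--Stewart--Tijdeman \cite{EMST} obtained $\exp(s^{1-1/m-\epsilon})$ solutions. The harder problem in which $S$ must consist of the smallest primes is treated by the circle method in \cite{LS} and \cite{Har}.

The use of pigeonhole arguments in towers of bounded root discriminant is the idea behind the recent disproof of the unit distance conjecture by OpenAI (see \cite{Remarks}). Bloom--Sawin--Schildkraut--Zhelezov \cite{BSSZ} applied towers of number fields and of function fields to the sum-product problem, and also obtained exponential lower bounds for linear equations in sufficiently many variables. Theorem~\ref{thmC} shows that four variables suffice. The number fields we use are obtained by the cutting technique of Hajir--Maire--Ramakrishna \cite{HMR}, and the curves are those of Ihara \cite{Ih}, Tsfasman--Vl\u{a}du\c{t}--Zink \cite{TVZ} and Garcia--Stichtenoth \cite{GS}.

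\section{Review of global fields}\label{sec:review}

In this section we fix notation and record two standard estimates, keeping track of their dependence on the field.

\subsection{Notation}

The pair $(K,\cO)$ is always of one of the following two kinds.
\begin{itemize}
\item $K$ is a number field of degree $n$, signature $(r_1,r_2)$ and discriminant $\Delta$, and $\cO$ is its ring of integers. We put $D=2^n|\Delta|$.
\item $K$ is the function field of a smooth, projective, geometrically connected curve $X/\F_q$ of genus $g$, and $\cO$ is the ring of functions regular away from a point $\infty\in X(\F_q)$. We put $D=q^{g+1}$.
\end{itemize}
In both cases $D\geq2$, and $\cO$ is a Dedekind domain with finite residue rings. By an ideal we mean a nonzero integral ideal. We write $\Nm\fa=|\cO/\fa|$, and $\Nm(a)=\Nm(a\cO)$ for $0\neq a\in\cO$. In the function field case $\Nm(a)=q^{-v_\infty(a)}$, and $U_T$ is the group of $S$-units for $S=T\cup\{\infty\}$. In the number field case $U_T$ has rank at most $|T|+n-1$.

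\subsection{Counting ideals}

\begin{lemma}\label{lem:ideals}
For every $\eta>0$ there is a constant $A(\eta)$, independent of $K$, such that for all real $V>0$ the number of ideals of norm at most $V$ is at most $D^{A(\eta)}V^{1+\eta}$.
\end{lemma}

\begin{proof}
The number in question is at most $V^{1+\eta}\sum_{\fa}\Nm\fa^{-1-\eta}$. For a number field, the sum is at most $\zeta(1+\eta)^n$, and $2^n\leq D$. For a function field, the sum is at most the value of the zeta function of $X$ at $1+\eta$. By Weil's theorem this is at most
\[
\frac{(1+q^{-1/2})^{2g}}{(1-q^{-1-\eta})(1-q^{-\eta})}\leq\frac{D^2}{(1-2^{-\eta})^2}.
\]
As $D\geq2$, the lemma follows.
\end{proof}

\subsection{Small elements of ideals}

\begin{lemma}\label{lem:box}
For every real $L\geq1$ there is a subset $B(L)\subset\cO$ such that:
\begin{enumerate}
\item every ideal of norm at most $L$ contains a nonzero element of $B(L)$;
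\item if $b_1,\dots,b_i\in B(L)$ with $i\leq4$, and $b=\pm b_1\pm\dots\pm b_i$ is nonzero, then $\Nm(b)\leq D^2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a number field, let $B(L)$ consist of the $a\in\cO$ all of whose conjugates have absolute value at most $(|\Delta|^{1/2}L)^{1/n}$. These inequalities define a compact symmetric convex subset of $\R^{r_1}\times\C^{r_2}$ of volume $2^{r_1}\pi^{r_2}|\Delta|^{1/2}L$. An ideal $\fa$ has covolume $2^{-r_2}|\Delta|^{1/2}\Nm\fa$, so (1) follows from Minkowski's theorem. In (2) we have $\Nm(b)\leq4^n|\Delta|^{1/2}L\leq D^2L$.

For a function field, let $B(L)$ be the $\F_q$-vector space of those $a\in\cO$ having a pole of order at most $\lfloor\log_qL\rfloor+g$ at $\infty$. If $\Nm\fa\leq L$, then Riemann--Roch gives
\[
\dim\bigl(B(L)\cap\fa\bigr)\geq\lfloor\log_qL\rfloor-\deg\fa+1\geq1.
\]
In (2) we have $b\in B(L)$, and so $\Nm(b)\leq q^gL$.
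\end{proof}

\section{Construction of the solutions}\label{sec:construction}

Throughout this section we fix $\alpha,\gamma\in(0,1)$. We let $Y\geq2$, and we let $T$ be a set of primes of $\cO$ of norm at most $Y$ satisfying \eqref{eq:H}, where $C$ is sufficiently large in terms of $\alpha$ and $\gamma$. Put
\[
Z=e^{E/2}.
\]
The symbol $o(1)$ denotes a real number whose absolute value is bounded by a function of $\alpha$, $\gamma$ and $C$ alone, tending to $0$ as $C\to\infty$. In particular, all estimates are uniform in $K$, $Y$ and $T$.

By \eqref{eq:H} we have $4\leq DY\leq Z^{2/C}$. Hence $D$, $Y$, $\log Z$ and all positive absolute constants are $Z^{o(1)}$. Moreover,
\begin{equation}\label{eq:count}
\#\{\fa:\Nm\fa\leq V\}\leq V Z^{o(1)}\qquad\text{for }0<V\leq Z^2.
\end{equation}
Indeed, Lemma~\ref{lem:ideals} bounds the left-hand side by $VZ^{2\eta+2A(\eta)/C}$ for every $\eta>0$, and we may let $\eta$ tend to $0$ sufficiently slowly as $C\to\infty$.

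\subsection{Smooth elements and smooth moduli}

Choose disjoint subsets $T_1,T_2\subset T$, each of cardinality $N=\lfloor|T|/2\rfloor$.

\begin{lemma}\label{lem:sets}
There exist real numbers $1\leq L\leq Z$ and $1\leq M\leq Z^\gamma$, an ideal $\fb$ with $\Nm\fb\leq2D^2$, a set $\cA$ of nonzero elements of $B(L)$, and a set $\cM$ of ideals, such that:
\begin{enumerate}
\item for each $a\in\cA$ we have $a\cO=\fa(a)\fb$, where $\fa(a)$ is a product of distinct primes of $T_1$, and the map $a\mapsto\fa(a)$ is injective;
\item each $\fm\in\cM$ is a product of distinct primes of $T_2$, satisfies $M/2<\Nm\fm\leq M$, and contains no element of $\cA$;
\item $|\cA|\geq Z^{\alpha+o(1)}$ and $|\cM|\geq Z^{\alpha\gamma+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=\lfloor NY^{-\alpha}\rfloor$ and $j=\lfloor\gamma k\rfloor$. Since $\log Z=\frac12|T|Y^{-\alpha}\log Y$, we have
\[
ZY^{-2}\leq Y^k\leq Z,\qquad Z^\gamma Y^{-3}\leq Y^j\leq Z^\gamma.
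\]
In particular $1\leq j\leq k$ when $C$ is large. As $N/j\geq N/k\geq Y^\alpha$, it follows that
\[
\binom Nk\geq\Bigl(\frac Nk\Bigr)^k\geq Z^{\alpha+o(1)},\qquad
\binom Nj\geq\Bigl(\frac Nj\Bigr)^j\geq Z^{\alpha\gamma+o(1)}.
\]

The products of $k$ distinct primes of $T_1$ have norms in $[1,Z]$. This range is covered by at most $1+\log_2Z$ intervals $(L/2,L]$ with $1\leq L\leq Z$. So we can fix $L$ such that at least $Z^{\alpha+o(1)}$ of these products $\fa$ satisfy $L/2<\Nm\fa\leq L$. For each of them, use Lemma~\ref{lem:box} to choose a nonzero $a\in\fa\cap B(L)$. The ideal $a\fa^{-1}$ has norm at most $D^2L/\Nm\fa\leq 2D^2$, so by \eqref{eq:count} it takes at most $Z^{o(1)}$ values. Let $\fb$ be a most frequent value, and let $\cA$ be the set of the corresponding elements $a$. Distinct $\fa$ give distinct $a$, because $a\cO=\fa\fb$. This proves (1) and the first half of (3).

In the same way, we can fix $1\leq M\leq Z^\gamma$ such that at least $Z^{\alpha\gamma+o(1)}$ products $\fm$ of $j$ distinct primes of $T_2$ have norm in $(M/2,M]$. By \eqref{eq:count}, at most $Z^{o(1)}$ of them divide $\fb$. Let $\cM$ consist of the others. If some $\fm\in\cM$ contained an element $a\in\cA$, then $\fm$ would divide $\fa(a)\fb$. Being coprime to $\fa(a)$, it would divide $\fb$, which has been excluded.
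\end{proof}

We keep the data of Lemma~\ref{lem:sets} for the rest of the section. Suppose that $\sigma\neq0$ is a signed sum of at most four elements of $\cA$, and that $\sigma\in\fm$ for some $\fm\in\cM$. Then
\begin{equation}\label{eq:cofactor}
\sigma\cO=\fm\fu\qquad\text{with}\qquad\Nm\fu\leq2D^2Z/M,
\end{equation}
by Lemma~\ref{lem:box}. By \eqref{eq:count}, the total number of ideals $\fu$ that can occur here is at most
\begin{equation}\label{eq:numcof}
Z^{1+o(1)}/M.
\end{equation}
For $a\in\cA$, the element $a/\sigma$ generates the fractional ideal
\begin{equation}\label{eq:ideal}
\fa(a)\,\fm^{-1}\cdot\fb\,\fu^{-1}.
\end{equation}
Since $T_1$ and $T_2$ are disjoint, once $\fu$ is fixed this fractional ideal determines both $a$ and $\fm$.

\subsection{Two variables}

\begin{theorem}\label{thm:two}
Let $\sqrt2-1<\alpha<1$. There are $c,C>0$, depending only on $\alpha$, such that if $T$ satisfies \eqref{eq:H}, then there is an ideal $\fd$ with $\Nm\fd\leq e^E$ for which $x+y=1$ has at least $e^{cE}$ solutions in $U_{T\cup\{\fp\,\mid\,\fd\}}$. Each of these solutions satisfies $v_\fp(x/y)=\pm1$ for some $\fp\in T$.
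\end{theorem}

\begin{proof}
The assumption on $\alpha$ gives $2\alpha+\alpha^2>1$, so we may choose $0<\gamma<\alpha$ with
\[
\delta:=2\alpha+\alpha\gamma-1>0.
\]
Let $\fm\in\cM$. By Cauchy--Schwarz there are at least $|\cA|^2/M$ pairs $(a,b)\in\cA^2$ with $a\equiv b\pmod\fm$. Exactly $|\cA|$ of them have $a=b$, and $|\cA|/M\geq Z^{\alpha-\gamma+o(1)}\geq2$ for large $C$. Hence there are at least $|\cA|^2|\cM|/(2M)$ triples
\[
(a,b,\fm)\in\cA\times\cA\times\cM\qquad\text{with}\qquad 0\neq a-b\in\fm.
\]
Each triple determines an ideal $\fu$ by \eqref{eq:cofactor}, with $\sigma=a-b$. By \eqref{eq:numcof}, some $\fu$ arises from at least
\[
\frac{|\cA|^2|\cM|}{2M}\cdot\frac{M}{Z^{1+o(1)}}\geq Z^{\delta+o(1)}
\]
triples. Fix this $\fu$ and put $\fd=\fb\fu$. Then $\Nm\fd\leq4D^4Z\leq Z^2=e^E$ for large $C$.

To each of these triples we attach the solution
\[
x=\frac{a}{a-b},\qquad y=\frac{-b}{a-b}.
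\]
By \eqref{eq:ideal}, both $x$ and $y$ lie in $U_{T\cup\{\fp\,\mid\,\fd\}}$, and the pair $(x,y)$ determines $(a,b,\fm)$. So for large $C$ we have found at least $Z^{\delta/2}=e^{\delta E/4}$ distinct solutions. Finally, $x/y$ generates $\fa(a)\fa(b)^{-1}$. This is a quotient of two different squarefree ideals supported on $T$, which gives the last assertion.
\end{proof}

\subsection{Four variables}

With sums of two elements of $\cA$ in place of single elements, one can take larger moduli. The additional work lies in excluding degenerate solutions.

\begin{theorem}\label{thm:four}
Let $\sqrt{3/2}-1<\alpha<1/2$. There are $c,C>0$, depending only on $\alpha$, such that if $K$ is a number field and $T$ satisfies \eqref{eq:H}, then there exist $w\in K^\times$ and $m\in\{3,4\}$ for which $x_1+\dots+x_m=1$ has at least $e^{cE}$ non-degenerate solutions in the group generated by $U_T$ and $w$.
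\end{theorem}

\begin{proof}
The assumption on $\alpha$ gives $4\alpha+2\alpha^2>1$, so we may choose $0<\gamma<2\alpha<1$ with
\[
\delta:=4\alpha+\alpha\gamma-1>0.
\]
For large $C$ we have
\begin{equation}\label{eq:64}
|\cA|^2/M\geq Z^{2\alpha-\gamma+o(1)}\geq64.
\end{equation}

Fix $\fm\in\cM$. Let $R$ be the number of $(a_1,a_2,a_3,a_4)\in\cA^4$ with
\[
\sigma:=a_1+a_2-a_3-a_4\in\fm,
\]
and let $P$ be the number of $(a,b)\in\cA^2$ with $a\equiv b\pmod\fm$. Cauchy--Schwarz and \eqref{eq:64} give $R\geq|\cA|^4/M\geq64|\cA|^2$. Also $R\geq P^2$, as one sees from the quadruples with $a_1\equiv a_3$ and $a_2\equiv a_4$. Among the $R$ quadruples, the number with $\{a_1,a_2\}\cap\{a_3,a_4\}\neq\emptyset$ is therefore at most
\[
4|\cA|P\leq4|\cA|\sqrt R\leq R/2.
\]
Letting $\fm$ vary, we obtain a set $\Omega$ of at least $|\cA|^4|\cM|/(2M)$ tuples $(a_1,a_2,a_3,a_4,\fm)$ with $\sigma\in\fm$ and $\{a_1,a_2\}\cap\{a_3,a_4\}=\emptyset$.

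We claim that for a tuple in $\Omega$, no nonempty proper subsum of $a_1+a_2-a_3-a_4$ vanishes. The single terms are nonzero, and so are the four differences $a_i-a_{i'}$ with $i\leq2<i'$. If $a_1+a_2=0$, then $a_1$ and $a_2$ generate the same ideal. Lemma~\ref{lem:sets}(1) then gives $a_1=a_2$, so $2a_1=0$, which is impossible. The same applies to $a_3+a_4$. If three of the terms sum to zero, then the fourth equals $\sigma$ and lies in $\fm$, contrary to Lemma~\ref{lem:sets}(2). This proves the claim.

Suppose first that at least half of the tuples in $\Omega$ have $\sigma\neq0$. By \eqref{eq:cofactor} and \eqref{eq:numcof}, there is an ideal $\fu$ such that $\sigma\cO=\fm\fu$ for at least
\[
\frac{|\cA|^4|\cM|}{4M}\cdot\frac{M}{Z^{1+o(1)}}\geq Z^{\delta+o(1)}
\]
tuples. By the claim, each of these gives a non-degenerate solution
\[
(x_1,x_2,x_3,x_4)=\sigma^{-1}(a_1,a_2,-a_3,-a_4).
\]
By \eqref{eq:ideal}, distinct tuples give distinct solutions, and all coordinates of all these solutions lie in a single coset $wU_T$.

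Suppose instead that at least half of the tuples in $\Omega$ have $\sigma=0$. Then these tuples involve at least $|\cA|^4/(4M)$ distinct quadruples. Some value of $a_4$ is shared by at least $|\cA|^3/(4M)\geq|\cA|$ of the quadruples, by \eqref{eq:64}. For these,
\[
(x_1,x_2,x_3)=a_4^{-1}(a_1,a_2,-a_3)
\]
are distinct solutions in $U_T$ of the equation in three variables, and they are non-degenerate by the claim. Their number is at least $Z^{\alpha+o(1)}$, and we take $w=1$.

In both cases the theorem holds with $c=\min(\alpha,\delta)/4$ once $C$ is large.
\end{proof}

\section{Verifying the hypothesis}\label{sec:towers}

The aim of this section is to exhibit global fields of unbounded genus or degree in which \eqref{eq:H} holds with $Y$ fixed.

\subsection{Curves with many points}

Let $Q$ be a power of a prime $p$ and put $q=Q^2$. For a real number $G\geq2$, we say that a curve $X/\F_q$ is \emph{$G$-good} if its genus is at most $G$ and
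\[
|X(\F_q)|\geq(Q-1)G.
\]
We use the following two classical families.
\begin{itemize}
\item[(i)] If $Q=p$ and $\ell\neq p$ is prime, then the modular curve $X_0(\ell)$ over $\F_{p^2}$ has genus at most $(\ell+1)/12$ and at least $(p-1)(\ell+1)/12$ rational points \cite{Ih,TVZ}.
\item[(ii)] For every $Q$ and every $i\geq1$, the $i$-th curve in the tower of Garcia--Stichtenoth \cite{GS} over $\F_{Q^2}$ has genus at most $Q^i$ and at least $(Q-1)Q^i$ rational points.
\end{itemize}
Thus $G$-good curves exist for an unbounded increasing sequence of values of $G$ in which consecutive terms have ratio at most $\rho$. Here $\rho=2$ in case (i), by Bertrand's postulate applied to the primes $\ell>\max(p,23)$, and $\rho=Q$ in case (ii).

\begin{prop}\label{prop:curves}
Let $\alpha=5/12$, let $C>0$, and suppose that $Q\geq\max(4,(4C)^6)$. Let $X/\F_q$ be $G$-good and let $\infty\in X(\F_q)$. Then there is a set $T$ of primes of $\cO$ of norm $Y=q$ satisfying \eqref{eq:H}, with
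\[
|T|\leq QG-1\qquad\text{and}\qquad E\geq\tfrac12Q^{1/6}G\log q.
\]
\end{prop}

\begin{proof}
Let $T$ consist of $\lfloor(Q-1)G\rfloor-1$ rational points other than $\infty$. Since $Q\geq4$ and $G\geq2$, we have $|T|\geq(Q-1)G-2\geq QG/2$. Therefore
\[
E=|T|\,Q^{-5/6}\log q\geq\tfrac12Q^{1/6}G\log q\geq2CG\log q.
\]
On the other hand, $\log(DY)=(g+2)\log q\leq2G\log q$.
\end{proof}

\subsection{Towers of number fields}

For a pro-$2$ group $\mathcal G$, write $d(\mathcal G)$ and $r(\mathcal G)$ for its generator and relation ranks. We use two standard theorems.
\begin{itemize}
\item If $\mathcal G$ is the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside a finite set of odd primes, then $r(\mathcal G)\leq d(\mathcal G)+1$ (Shafarevich; see \cite[Ch.~11]{Ko}).
\item If $\mathcal G$ is finite and nontrivial, then $r(\mathcal G)>d(\mathcal G)^2/4$ (Golod--Shafarevich; see \cite[\S3.9]{NSW}).
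\end{itemize}

\begin{prop}\label{prop:fields}
Let $\alpha=23/100$ and let $C>0$. There are an integer $t\geq2$ and a real number $Y\geq2$ with the following property. For every power of two $n$, there are a totally real field $K$ of degree $n$ and a set $T$ of primes of $K$ of norm at most $Y$ satisfying \eqref{eq:H}, with
\[
|T|\leq nt^2/5\qquad\text{and}\qquad E\geq n.
\]
\end{prop}

\begin{proof}
Let $t$ be large, and let $\Sigma$ consist of the first $t$ primes congruent to $1$ modulo $4$. Let $\mathcal G$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $\Sigma$. Its maximal elementary abelian subextension is $\Q(\sqrt\ell:\ell\in\Sigma)$, so $d(\mathcal G)=t$ and $r(\mathcal G)\leq t+1$.

Let $\Pi$ consist of the first $\lfloor t^2/5\rfloor$ primes outside $\Sigma$. Following \cite{HMR}, choose a Frobenius element in $\mathcal G$ for each prime of $\Pi$, and let $\mathcal G'$ be the quotient of $\mathcal G$ by the closed normal subgroup generated by their squares. These squares lie in the Frattini subgroup. Hence $d(\mathcal G')=t$ and, for large $t$,
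\[
r(\mathcal G')\leq t+1+t^2/5\leq t^2/4.
\]
So $\mathcal G'$ is an infinite pro-$2$ group, and it has a quotient of order $n$ for every power of two $n$. Let $K$ be the corresponding Galois extension of $\Q$, and let $T$ be the set of primes of $K$ above $\Pi$.

The field $K$ is totally real, unramified outside $\Sigma$, and tamely ramified at $\Sigma$. Thus, by the prime number theorem for arithmetic progressions,
\[
\log D\leq n\log2+n\sum_{\ell\in\Sigma}\log\ell=O(nt\log t),
\]
with an absolute implied constant. The primes of $\Pi$ are $O(t^2\log t)$, and they are unramified in $K$ with residue degree at most $2$. So for large $t$ every prime of $T$ has norm at most $Y:=t^{4.1}$, and $nt^2/11\leq|T|\leq nt^2/5$. Since $4.1\,\alpha=0.943$, we get
\[
E\geq\tfrac1{11}\,n\,t^{1.057}\log Y\geq nt^{1.05},
\]
whereas $\log(DY)=O(nt\log t)$. The proposition follows on fixing $t$ large in terms of $C$. None of the conditions imposed on $t$ involves $n$.
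\end{proof}

\section{Applications}

We now apply the results of Section~\ref{sec:construction} to the fields of Section~\ref{sec:towers}.

\subsection{The unit equation in positive characteristic}

\begin{theorem}\label{thm:charp}
There is an absolute constant $c>0$ such that $\cN_p(s)\geq\exp(c\,p^{-5/6}s)$ for every prime $p$ and every $s$ sufficiently large in terms of $p$.
\end{theorem}

\begin{proof}
Take $\alpha=5/12$. Then $2\alpha+\alpha^2=145/144>1$, so $\alpha>\sqrt2-1$. Let $c_0$ and $C$ be the constants of Theorem~\ref{thm:two}, and put $Q_0=\max(4,(4C)^6)$.

If $p\geq Q_0$, take $Q=p$ and use family (i), so that $\rho=2$. If $p<Q_0$, let $Q$ be the least power of $p$ with $Q\geq Q_0$ and use family (ii), so that $\rho=Q<Q_0^2$. In both cases
\begin{equation}\label{eq:rho}
\rho\,Q^{5/6}\leq Q_0^4\,p^{5/6}.
\end{equation}
For $s$ large in terms of $p$, the chosen family contains a $G$-good curve $X$ with
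\[
\frac{s}{2Q\rho}\leq G\leq\frac{s}{2Q}.
\]
Let $K$ be its function field. Choose $\infty$ and $T$ as in Proposition~\ref{prop:curves}, and let $\fd$ be the ideal given by Theorem~\ref{thm:two}.

Every prime of $\cO$ has norm at least $q$, so $\fd$ has at most $E/\log q=|T|q^{-\alpha}\leq|T|$ prime factors. The set $T\cup\{\fp\mid\fd\}\cup\{\infty\}$ therefore has at most $2|T|+1\leq2QG\leq s$ elements. Enlarge it to a set $S$ of exactly $s$ places. Theorem~\ref{thm:two} gives at least $e^{c_0E}$ solutions of $x+y=1$ in $S$-units, and by Proposition~\ref{prop:curves} and \eqref{eq:rho},
\[
E\geq\tfrac12Q^{1/6}G\geq\frac{s}{4\rho\,Q^{5/6}}\geq\frac{s}{4Q_0^4\,p^{5/6}}.
\]

If one of these solutions had $x\in K^p$, then $y=1-x$ and $x/y$ would also lie in $K^p$. This is impossible, since $x/y$ has valuation $\pm1$ at some place. So the theorem holds with $c=c_0/(4Q_0^4)$.
\end{proof}

Together with the upper bound of \cite{KP}, this proves Theorem~\ref{thmB}.

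\begin{cor}\label{cor:ell}
Let $p$ be odd, let $s$ be sufficiently large in terms of $p$, and let $c$ be as in Theorem~\ref{thm:charp}. There are a global function field $K$ of characteristic $p$ and a set $S$ of $s$ places such that at least $\frac16\exp(c\,p^{-5/6}s)$ elements of $K\smallsetminus K^p$ are $j$-invariants of elliptic curves over $K$ with good reduction outside $S$.
\end{cor}

\begin{proof}
Take $K$ and $S$ as above. If $\lambda$ and $1-\lambda$ are $S$-units, then the Legendre curve $v^2=u(u-1)(u-\lambda)$ has $S$-integral coefficients and discriminant $16\lambda^2(1-\lambda)^2$, so it has good reduction outside $S$. The map $\lambda\mapsto j$ is a separable rational function of degree $6$. It is thus at most six-to-one, and $\lambda\notin K^p$ implies $dj=j'(\lambda)\,d\lambda\neq0$, that is, $j\notin K^p$.
\end{proof}

\subsection{Linear equations in characteristic zero}

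\begin{lemma}\label{lem:split}
Let $\Gamma$ be a finitely generated subgroup of the multiplicative group of a field of characteristic zero. Suppose that \eqref{eq:unit} has at least $W$ non-degenerate solutions, where $W$ is finite. Then for some $\lambda\in\Q\smallsetminus\{0,1\}$, the equation in $m+1$ variables has at least $W$ non-degenerate solutions in the group generated by $\Gamma$, $\lambda$ and $1-\lambda$.
\end{lemma}

\begin{proof}
Take a finite set of at least $W$ non-degenerate solutions, and apply the injective map
\[
(x_1,\dots,x_m)\longmapsto\bigl(x_1,\dots,x_{m-1},\lambda x_m,(1-\lambda)x_m\bigr).
\]
A nonempty subsum containing both or neither of the last two terms is a subsum of the original solution, so it is nonzero. A subsum containing exactly one of them is a nonconstant affine function of $\lambda$. Hence all but finitely many $\lambda\in\Q$ have the required property.
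\end{proof}

\begin{theorem}\label{thm:char0}
There is an absolute constant $c>0$ such that, for every $m\geq4$ and every $r$ sufficiently large in terms of $m$, there is a finitely generated group $\Gamma\subset\R^\times$ of rank $r$, consisting of totally real algebraic numbers, for which \eqref{eq:unit} has at least $e^{cr}$ non-degenerate solutions.
\end{theorem}

\begin{proof}
Take $\alpha=23/100$, so that $4\alpha+2\alpha^2=1.0258>1$. Let $c_0$ and $C$ be the constants of Theorem~\ref{thm:four}, and let $t$ be the integer given by Proposition~\ref{prop:fields}. Suppose that $r\geq\max(2t^2,4m)$, and let $n$ be the largest power of two with $nt^2\leq r/2$. Then $n\geq r/(4t^2)$.

Let $K\subset\R$ and $T$ be as in Proposition~\ref{prop:fields}. By Theorem~\ref{thm:four}, the equation in three or four variables has at least $e^{c_0n}$ non-degenerate solutions in a finitely generated subgroup of $K^\times$ of rank at most $|T|+n\leq nt^2$. Applying Lemma~\ref{lem:split} at most $m-3$ times, we obtain at least $e^{c_0n}$ non-degenerate solutions in $m$ variables, in a finitely generated subgroup of $K^\times$ of rank at most $nt^2+2m\leq r$. Adjoining suitable rational primes raises the rank to exactly $r$. The theorem follows with $c=c_0/(4t^2)$.
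\end{proof}

\begin{thebibliography}{EMST03}

\bibitem[ABG$^+$26]{Remarks}
N.~Alon, T.~F. Bloom, W.~T. Gowers, D.~Litt, W.~Sawin, A.~Shankar, J.~Tsimerman, V.~Wang, and M.~M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, preprint, 2026.

\bibitem[BS96]{BS}
F.~Beukers and H.~P. Schlickewei, \emph{The equation $x+y=1$ in finitely generated groups}, Acta Arith. \textbf{78} (1996), 189--199.

\bibitem[BSSZ26]{BSSZ}
T.~F. Bloom, W.~Sawin, C.~Schildkraut, and D.~Zhelezov, \emph{The sum-product conjecture is false for real numbers}, preprint, 2026.

\bibitem[EMST03]{EMST}
J.-H. Evertse, P.~Moree, C.~L. Stewart, and R.~Tijdeman, \emph{Multivariate Diophantine equations with many solutions}, Acta Arith. \textbf{107} (2003), 103--125.

\bibitem[ESS02]{ESS}
J.-H. Evertse, H.~P. Schlickewei, and W.~M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. (2) \textbf{155} (2002), 807--836.

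\bibitem[EST88]{EST}
P.~Erd\H{o}s, C.~L. Stewart, and R.~Tijdeman, \emph{Some Diophantine equations with many solutions}, Compositio Math. \textbf{66} (1988), 37--56.

\bibitem[Eve84]{Ev}
J.-H. Evertse, \emph{On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. \textbf{75} (1984), 561--584.

\bibitem[GS96]{GS}
A.~Garcia and H.~Stichtenoth, \emph{On the asymptotic behaviour of some towers of function fields over finite fields}, J. Number Theory \textbf{61} (1996), 248--273.

\bibitem[Har16]{Har}
A.~J. Harper, \emph{Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers}, Compos. Math. \textbf{152} (2016), 1121--1158.

\bibitem[HMR21]{HMR}
F.~Hajir, C.~Maire, and R.~Ramakrishna, \emph{Cutting towers of number fields}, Ann. Math. Qu\'e. \textbf{45} (2021), 321--345.

\bibitem[Iha81]{Ih}
Y.~Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 721--724.

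\bibitem[Koc02]{Ko}
H.~Koch, \emph{Galois theory of $p$-extensions}, Springer Monographs in Mathematics, Springer, 2002.

\bibitem[KP17]{KP}
P.~Koymans and C.~Pagano, \emph{On the equation $X_1+X_2=1$ in finitely generated multiplicative groups in positive characteristic}, Q. J. Math. \textbf{68} (2017), 923--934.

\bibitem[KS07]{KS}
S.~Konyagin and K.~Soundararajan, \emph{Two $S$-unit equations with many solutions}, J. Number Theory \textbf{124} (2007), 193--199.

\bibitem[LS12]{LS}
J.~C. Lagarias and K.~Soundararajan, \emph{Counting smooth solutions to the equation $A+B=C$}, Proc. Lond. Math. Soc. (3) \textbf{104} (2012), 770--798.

\bibitem[NSW08]{NSW}
J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Grundlehren Math. Wiss., vol. 323, Springer, 2008.

\bibitem[TVZ82]{TVZ}
M.~A. Tsfasman, S.~G. Vl\u{a}du\c{t}, and Th. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982), 21--28.

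\bibitem[Vol98]{Vol}
J.~F. Voloch, \emph{The equation $ax+by=1$ in characteristic $p$}, J. Number Theory \textbf{73} (1998), 195--200.

\end{thebibliography}

\end{document}
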